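\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\x}{\bm{x}}
\newcommand{\y}{\bm{y}}
\newcommand{\z}{\bm{z}}
\newcommand{\ba}{\bm{a}}
\newcommand{\bv}{\bm{v}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Rational points on random Calabi--Yau hypersurfaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study hypersurfaces of degree $d$ in $\p^{d-1}$ of height at most $A$, as $d\to\infty$ with $3.6^d\leq A\leq4^d$. We show that almost all of them have a rational point, although almost none has a point of height at most $A^{d/8}$. After discarding an explicit sparse set of points, we prove that the conjectured asymptotic $c_d(\log B)/A$ holds for almost every individual hypersurface, and that the logarithmic heights of the points form a Poisson process. The main tool is a bound for the successive minima of the lattice of forms vanishing at a typical point, valid up to doubly exponential heights.
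\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $\mathbb{V}_d$ be the set of hypersurfaces of degree $d$ in $\p^{d-1}$ over $\Q$. Its smooth members have trivial canonical bundle. They are K3 surfaces when $d=4$, and Calabi--Yau varieties of Picard rank one when $d\geq5$. The defining form has $N=\binom{2d-1}{d}\asymp4^d/\sqrt d$ coefficients.

We write $\|\cdot\|$ for the Euclidean norm and $|\cdot|$ for the maximum norm. For $V\in\mathbb{V}_d$, let $H(V)$ be the Euclidean norm of a primitive coefficient vector, and put
\[
\mathcal{F}_A:=\{V\in\mathbb{V}_d:H(V)\leq A\}.
\]
Probability and expectation on $\mathcal{F}_A$ are denoted by $\Pr_A$ and $\E_A$. We identify a point of $\p^{d-1}(\Q)$ with a primitive vector $\x\in\Z^d$, taken up to sign, and set $H(\x)=|\x|$. Let $M(V)$ be the least height of a rational point of $V$, with $M(V)=\infty$ if there is none. Finally, let $\nu:\R^d\to\R^N$ list the monomials of degree $d$, let $C_r$ be the volume of the unit ball in $\R^r$, and define
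\[
\kappa_d:=\int_{S^{d-1}}\frac{d\sigma(\bm{t})}{\|\nu(\bm{t})\|},
\qquad
c_d:=\frac{C_{N-1}}{2C_N}\,\kappa_d.
\]

Poonen and Voloch \cite{PV} conjectured that almost all Fano hypersurfaces of a given degree and dimension satisfy the Hasse principle, and that almost no hypersurface of general type has a rational point. The Fano case has been settled by Browning--Le Boudec--Sawin \cite{BLS} and Browning--Zanoli \cite{BZ}. The family $\mathbb{V}_d$ lies on the boundary between the two regimes. Here a heuristic of van Luijk, reported in \cite{LB}, predicts that the number of points of height at most $B$ grows like $\log B$. For fixed $d$, Le Boudec \cite{LB} observed that its average over $\mathcal{F}_A$ is asymptotic to
\begin{equation}\label{eq:prediction}
c_d\frac{\log B}{A}
\end{equation}
when $B\to\infty$ and $B=o(A)$, up to zeta factors which tend to $1$ as $d\to\infty$. For $d=4$, Zanoli \cite{Zan} extended this to $B=O(A^2)$ and showed that almost no quartic surface has a point of height $o(H(V)^{5/2})$. She also noted that \eqref{eq:prediction} suggests a smallest point of exponential height.

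In these results the average tends to zero, so they cannot produce points. The Hasse principle is now known for certain K3 surfaces attached to curves of genus one \cite{CTS}, but the method does not apply to a general member of $\mathbb{V}_d$. Browning and Sawin \cite{BS} let the degree and dimension grow and take coefficients $\pm1$. They find rational points with coordinates in $\{0,\pm1\}$, even beyond the Fano range. Points of this kind disappear once the coefficients are large enough.

Our aim is to reach the range in which \eqref{eq:prediction} exceeds $1$, in a family with no small points. The price is that the dimension must grow with the height. We shall see that $\pi^d\ll c_d\ll d^{5/4}\pi^d$, and we assume throughout that
\begin{equation}\label{eq:range}
d\to\infty,\qquad 3.6^d\leq A\leq4^d.
\end{equation}
A property holds for \emph{almost every} $V$ if its probability tends to $1$, uniformly in this range.

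\begin{theorem}\label{thm:main}
Almost every $V\in\mathcal{F}_A$ is smooth, has a rational point, and satisfies
\[
A^{d/8}<M(V)\leq\exp(1.29^d).
\]
\end{theorem}

Thus the Hasse principle holds for almost every $V$, while the smallest point is not bounded by any fixed power of $H(V)$.

To count the points, let $\Lambda_{\x}\subset\Z^N$ be the lattice of forms of degree $d$ vanishing at $\x$. Adapting the terminology of \cite{Zan,BZ}, we call $\x$ \emph{good} if the largest successive minimum of $\Lambda_{\x}$ is at most $1.5^d$, and \emph{bad} otherwise. This does not depend on $V$ or $A$. The linear forms $x_iX_j-x_jX_i$ show that $\x$ is good when $\sqrt2H(\x)\leq1.5^d$. Most points remain good far beyond this.

\begin{theorem}\label{thm:good}
There is an absolute constant $c>0$ such that, for large $d$ and $1\leq B\leq\exp(1.29^d)$, the proportion of bad points among the points of $\p^{d-1}(\Q)$ of height at most $B$ is at most $d^{-cd}$.
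\end{theorem}

Let $N_V^{\mathrm g}(B)$ be the number of good rational points of $V$ of height at most $B$, and let $M^{\mathrm g}(V)$ be their least height.

\begin{theorem}\label{thm:asymptotic}
Suppose that $\log B\leq1.29^d$ and $c_d(\log B)/A\to\infty$. Then, for almost every $V\in\mathcal{F}_A$,
\[
N_V^{\mathrm g}(B)=(1+o(1))\,c_d\frac{\log B}{A}.
\]
\end{theorem}

\begin{theorem}\label{thm:poisson}
Let $U\subset(0,\infty)$ be a fixed finite union of intervals $(u,u']$. The number of good points $\x\in V(\Q)$ with $c_dA^{-1}\log H(\x)\in U$ converges in distribution to a Poisson variable whose mean is the length of $U$. Moreover, for each $u>0$,
\[
{\Pr}_A\left(M^{\mathrm g}(V)>\exp\left(\frac{uA}{c_d}\right)\right)\longrightarrow e^{-u}.
\]
\end{theorem}

In the range \eqref{eq:range} we have $A^{0.1}\leq A/c_d\leq A^{0.18}$. The smallest good point is therefore exponential in a power of $A$, exactly as \eqref{eq:prediction} suggests.

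These results have two limitations. First, they say nothing about a fixed $d$, and the existence of points on random quartic surfaces remains open. A lattice $\Lambda_{\x}$ spanned by vectors of norm at most $A$ has $H(\x)^d\leq A^{N-1}$, which confines any argument of our type to $A\leq(4\pi)^{d+o(d)}$. Second, Theorems~\ref{thm:asymptotic} and~\ref{thm:poisson} omit the bad points. To prove the law of Theorem~\ref{thm:poisson} for $M(V)$, one would have to exclude points of enormous height on the coordinate plane sections of $V$. This is a form of the open general type conjecture of Poonen and Voloch. Theorem~\ref{thm:main} concerns all rational points.

The heart of the proof is Theorem~\ref{thm:good}, together with a version for tuples of points. By duality, we must show that few $\x$ admit a non-trivial frequency $\alpha$ which brings every monomial $\alpha v(\x)$ of a given degree close to an integer. For fixed $\alpha$, a large set of such $\x$ contains a tree which branches almost fully in many coordinates. Along this tree, good rational approximations to the values of a multi-affine polynomial propagate to its leading coefficient, with a loss that does not compound exponentially in the degree. This contradicts the arithmetic of $\alpha$. To pass from one point to two we multiply forms, as is done with linear forms in \cite{BZ}. The Poisson law then follows from truncated moments.

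Section~\ref{sec:geometry} develops the geometry of numbers that we need in growing dimension. Theorem~\ref{thm:good} is proved in Section~\ref{sec:density}, and Theorems~\ref{thm:asymptotic} and~\ref{thm:poisson} in Section~\ref{sec:moments}. In Section~\ref{sec:minimal} we rule out small points, prove smoothness and deduce Theorem~\ref{thm:main}.

\section{Geometry of numbers}\label{sec:geometry}

From now on $d$ is large and $k$ is a fixed positive integer, on which implied constants may depend. We put
\[
L=1.29^d,\qquad n=\lfloor d/8\rfloor,\qquad \varpi=\frac{C_{N-1}}{C_NA}\sim\frac1A\sqrt{\frac N{2\pi}}.
\]
The distance from $\beta\in\R$ to the nearest integer is $\langle\beta\rangle$.

Let $\Lambda$ be a lattice of rank $r$, with largest successive minimum $\lambda_r(\Lambda)$. Let $\mu(\Lambda)$ be the least norm of a non-zero vector in the dual lattice $\Lambda^*$, and put $\rho_s(\Lambda)=\sum_{\bv\in\Lambda}e^{-\pi\|\bv\|^2/s^2}$. Poisson summation and Banaszczyk's transference theorem \cite{Ban} give
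\begin{equation}\label{eq:duality}
\rho_s(\Lambda)=\frac{s^r}{\det\Lambda}\,\rho_{1/s}(\Lambda^*),
\qquad
1\leq\mu(\Lambda)\lambda_r(\Lambda)\leq r.
\end{equation}
The \emph{Gaussian distribution} with parameter $s$ gives $\bv\in\Lambda$ a probability proportional to $e^{-\pi\|\bv\|^2/s^2}$. Its covariance is at most $s^2/2\pi$ in every direction \cite{Ban}. We also use Blichfeldt's inequality \cite{Bli}: a convex body of volume $\mathcal{V}$ in the span of $\Lambda$, containing $\bm0$ and $r$ independent lattice points, contains at most $r!\,\mathcal{V}/\det\Lambda+r$ lattice points.

The following count uses theta functions, in the spirit of \cite{MO}. Its hypothesis is a bound for the smoothing parameter of \cite{MR}.

\begin{lemma}\label{lem:count}
Suppose that $r\to\infty$, $\rho_{1/s_0}(\Lambda^*)\to1$ and $R/(s_0\sqrt r)\to\infty$. Then every coset of $\Lambda$ in its span has $(1+o(1))C_rR^r/\det\Lambda$ points of norm at most $R$.
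\end{lemma}

\begin{proof}
Put $s^2=2\pi R^2/r$ and $\psi(u)=e^u\mathbf{1}_{u\leq0}$. The indicator function of the ball is
\[
e^{r/2}e^{-\pi\|\bv\|^2/s^2}\,\psi\left(\pi\|\bv\|^2/s^2-r/2\right).
\]
Fix $\eta\in(0,1)$. The Beurling--Selberg construction \cite{Vaa} provides $T=T(\eta)$ and functions $\psi^\pm(u)=\int_{-T}^T\phi^\pm(\tau)e^{i\tau u}d\tau$, with $\phi^\pm\ll1$, such that $\psi^-\leq\psi\leq\psi^+$ and $\int(\psi^+-\psi^-)\leq\eta$. Eventually $s^2/(1+T^2)\geq s_0^2$. Poisson summation over the coset then gives
\[
\sum_{\bv}e^{-\pi(1-i\tau)\|\bv\|^2/s^2}=(1+o(1))\frac{s^r}{\det\Lambda}(1-i\tau)^{-r/2}
\qquad(|\tau|\leq T).
\]
We have $\int(1+\tau^2)^{-r/4}d\tau\ll r^{-1/2}$. Replacing $\psi$ by $\psi^\pm$ therefore bounds the count above and below by
\[
\frac{e^{r/2}s^r}{\det\Lambda}\left(\int\psi^\pm(u)p(u)\,du+o(r^{-1/2})\right),
\]
where $p$ is the density of a centred gamma variable of shape $r/2$. Now $p\ll r^{-1/2}$ everywhere and $p\gg r^{-1/2}$ on $[-1,0]$. Also
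\begin{equation}\label{eq:volume}
C_rR^r=e^{r/2}s^r\int\psi(u)p(u)\,du\asymp e^{r/2}s^rr^{-1/2}.
\end{equation}
The relative error is thus $O(\eta)+o(1)$.
\end{proof}

Let $\nu_m:\R^d\to\R^{N_m}$ list the monomials of degree $m$, so that $N_m\leq4^d$ for $m\leq d$. For a tuple $\Xi=(\x_1,\dots,\x_k)$ of integer vectors, let $E_m(\Xi)$ be the real span of the $\nu_m(\x_j)$. Let $\Lambda^{(m)}_\Xi$ be the lattice of integral forms of degree $m$ vanishing on $\Xi$, and write $\Lambda_\Xi=\Lambda_\Xi^{(d)}$. The dual of $\Lambda^{(m)}_\Xi$ is the projection of $\Z^{N_m}$ orthogonally to $E_m(\Xi)$. Hence
\[
\mu_m(\Xi):=\mu\bigl(\Lambda_\Xi^{(m)}\bigr)=\min\left\{\dist(\y,E_m(\Xi)):\y\in\Z^{N_m}\setminus E_m(\Xi)\right\}\leq1.
\]
We view $\y\in\R^{N_m}$ as a linear functional on forms of degree $m$. For a form $G$, let $G\circ\y$ be the functional $G'\mapsto\y(GG')$. Then $G\circ\nu_m(\x)=G(\x)\nu_{m-\deg G}(\x)$. If $G$ is a monomial, then $G\circ\y$ consists of some of the coordinates of $\y$.

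The next statement is well known; see \cite{CH} for a more general result.

\begin{lemma}\label{lem:product}
Let $\x_1,\dots,\x_k$ be distinct points and let $m\geq k$. The real forms of degree $m$ vanishing at all of them are spanned by products $\ell_1\cdots\ell_kv$, where $\ell_j$ is a linear form vanishing at $\x_j$ and $v$ is a monomial.
\end{lemma}

\begin{proof}
We show that a functional $\y$ killing these products lies in $E_m(\Xi)$. This is clear for $k=1$. For $k\geq2$, induction gives $\ell\circ\y=\sum_{j<k}b_j(\ell)\nu_{m-1}(\x_j)$ whenever $\ell(\x_k)=0$. The vectors $\nu_{m-2}(\x_j)$ with $j<k$ are independent, so the symmetry of $\ell\ell'\circ\y$ gives $b_j(\ell)\ell'(\x_j)=b_j(\ell')\ell(\x_j)$. Thus $b_j(\ell)=b_j\ell(\x_j)$ for constants $b_j$. Now $\y-\sum_{j<k}b_j\nu_m(\x_j)$ is killed by every such $\ell$, and so it is a multiple of $\nu_m(\x_k)$.
\end{proof}

Consequently, if $m'\geq m\geq k$ and $\y\notin E_{m'}(\Xi)$, there is a monomial $v$ of degree $m'-m$ with $v\circ\y\notin E_m(\Xi)$. In particular,
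\begin{equation}\label{eq:monotone}
\mu_{m'}(\Xi)\geq\mu_m(\Xi)\qquad(m'\geq m\geq k).
\end{equation}
Both statements remain true if $\Xi$ contains zero or proportional vectors, since these can be deleted.

\begin{lemma}\label{lem:probability}
Let $\Xi$ consist of $k$ distinct points of height at most $e^L$.
\begin{enumerate}
\item If $k\leq m\leq d$ and $s\geq1.137^d/\mu_m(\Xi)$, then $\rho_{1/s}\bigl(\Lambda_\Xi^{(m)*}\bigr)=1+o(1)$.
\item If $\mu_d(\Xi)\geq2.3^d/A$, then ${\Pr}_A(\Xi\subset V)\sim\varpi^k/\det\Lambda_\Xi$. In particular this holds if $\mu_d(\Xi)\geq1.5^{-d}$, and so it holds for a single good point.
\end{enumerate}
The estimates are uniform in $\Xi$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_\Xi^{(m)}$ and $\mu=\mu(\Lambda)$. We have $\det\Lambda\leq\prod_j\|\nu_m(\x_j)\|\leq e^{O(dL)}$. Applying \eqref{eq:duality} to $\Lambda$ and to $\Z^{N_m}\supset\Lambda$ gives
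\[
\rho_{1/d}(\Lambda^*)\leq d^k\det\Lambda\cdot\rho_{1/d}(\Z)^{N_m}\leq e^{O(dL)}.
\]
Moreover $\rho_{1/s}(\Lambda^*)-1\leq e^{-\pi(s^2-d^2)\mu^2}\rho_{1/d}(\Lambda^*)$. This proves (1), since $1.137^2>1.29$.

For (2), take $s_0=(1.137/2.3)^dA$. Since $\sqrt N\leq2^d$, Lemma~\ref{lem:count} applies to $\Lambda_\Xi$ and to $\Z^N$, with $R=A$ or $R=A/2$. In either lattice, an imprimitive vector of norm at most $A$ is $q$ times a vector of norm at most $A/2$, with $q\leq A$. Such vectors form a proportion $O(A2^{-N})$. It remains to divide the two counts, noting that $C_{N-k}/C_N\sim(C_{N-1}/C_N)^k$. The last assertions follow from \eqref{eq:range} and \eqref{eq:duality}.
\end{proof}

We call a tuple $\Xi$ \emph{free} if $\mu_n(\Xi)\geq1/d$. A point is free if it is free as a tuple of length one.

\begin{lemma}\label{lem:extension}
Every free point is good. Moreover, let $\Xi$ be a free tuple of $k$ distinct points and let $\x\notin\Xi$ be a free point, all of height at most $e^L$. Then $\mu_d(\Xi,\x)\geq1.25^{-d}$.
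\end{lemma}

\begin{proof}
If $\x$ is free, then \eqref{eq:duality} shows that the span of $\Lambda^{(n)}_{\x}$ has a basis of lattice vectors of norm at most $dN_n$. We have $N_n\leq9^n(9/8)^d\leq1.49^d$. Multiplying these forms by monomials shows that $\x$ is good.

For the second part, write $\Lambda=\Lambda_\Xi^{(n)}$ and $\Lambda'=\Lambda_{\x}^{(n)}$, and let $\y$ be a non-zero vector in the dual of $\Lambda^{(2n)}_{\Xi,\x}$. The pairing $(G,G')\mapsto\y(GG')$ on $\Lambda\times\Lambda'$ is integral, and it is non-zero by Lemma~\ref{lem:product}. It defines a non-zero linear map $\Phi:\Lambda\to\Lambda'^*$. A monomial of degree $2n$ is a product of two monomials of degree $n$ in at most $4^n$ ways. Hence $\Phi$ has Hilbert--Schmidt norm at most $2^n\|\y\|$.

Put $s=1.137^dd$ and let $r$ be the rank of $\Lambda$. The kernel of $\Phi$ has rank at most $r-1$. By \eqref{eq:duality} and Lemma~\ref{lem:probability}(1),
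\[
\rho_{2s}(\ker\Phi)\leq2^{r-1}\rho_s(\ker\Phi)\leq2^{r-1}\rho_s(\Lambda)\leq\tfrac34\rho_{2s}(\Lambda).
\]
Draw $G\in\Lambda$ from the Gaussian distribution with parameter $2s$. With probability at least $1/4$ we have $\Phi(G)\neq0$, in which case $\|\Phi(G)\|\geq1/d$. Therefore
\[
\frac1{4d^2}\leq\E\|\Phi(G)\|^2\leq s^24^n\|\y\|^2.
\]
Since $1.137\cdot2^{1/8}<1.24$, we obtain $\mu_{2n}(\Xi,\x)\geq1.25^{-d}$. Now use \eqref{eq:monotone}.
\end{proof}

\section{The density of good points}\label{sec:density}

This section is devoted to the following result.

\begin{proposition}\label{prop:free}
There is a constant $c=c(k)>0$ with the following property. If $B_1,\dots,B_k$ are integers in $[d^5,2e^L]$, then the proportion of tuples $\Xi$ of integer vectors with $|\x_j|\leq B_j$ which are not free is at most $d^{-cd}$.
\end{proposition}

Theorem~\ref{thm:good} follows from the case $k=1$ and Lemma~\ref{lem:extension}. Indeed, all points of height at most $d^5$ are good, and most integer vectors in a cube are primitive.

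Fix an integer $B\geq1$ and put $I=\Z\cap[-B,B]$. For $j\geq1$ and $\beta\in\R$, define
\[
h_j(\beta)=\min_{q\geq1}\max\left(q,B^j\langle q\beta\rangle\right).
\]
We use three simple properties. Dirichlet's theorem gives $h_j\leq B^{j/2}$. Changing $\beta$ by at most $B^{-j}$ changes $h_j(\beta)$ by a factor of at most $2$. Finally, the set of $\beta\in\R/\Z$ with $h_j(\beta)\leq R$ has measure at most $2R^2B^{-j}$.

In the next two results $m\geq2$ is an integer, and $f$ is a parameter satisfying
\begin{equation}\label{eq:f}
K_0m^{200}\leq\log f\leq\tfrac14\log B
\end{equation}
for a sufficiently large absolute constant $K_0$.

\subsection*{Rational approximations along a progression}

\begin{lemma}\label{lem:progression}
Let $1\leq j\leq m$, $1\leq R\leq f^m$ and $\beta,\gamma\in\R$. The proportion of $t\in I$ with $h_j(t\beta+\gamma)\leq R$ is
\[
\ll\frac{R^3}{B^j}+f^{1/75}\left(\frac1{f^2}+\frac R{h_{j+1}(\beta)}\right).
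\]
\end{lemma}

\begin{proof}
For each such $t$, choose coprime $a_t,q_t$ with $1\leq q_t\leq R$ and $|q_t(t\beta+\gamma)-a_t|\leq R/B^j$. The integer vectors $(tq_t,q_t,a_t)$ are distinct and lie in a symmetric parallelepiped of volume $8BR^3/B^j$. If they span $\R^3$, Blichfeldt's inequality gives the first term. So suppose that they lie in a plane.

We may assume that two of the values, say $t$ and $t'$, differ by at most $f^2$, since otherwise their proportion is $O(f^{-2})$. The equation of the plane then takes the form
\[
\frac{a_t}{q_t}=\frac{at+b}{Q},\qquad\gcd(a,b,Q)=1,\quad Q\geq1.
\]
Here $Q$ divides $(t'-t)q_tq_{t'}$, so $Q\leq f^{2m+2}$. Let $\omega\leq6m\log f$ be the number of prime factors of $Q$, and let $\tau$ be the number of its divisors up to $f^2$. Rankin's trick gives
\[
\tau\leq f^{1/100}\prod_{p\mid Q}\left(1-p^{-1/200}\right)^{-1}\leq f^{1/100}\exp\left(O(\omega^{199/200})\right).
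\]
Hence $\tau(1+\omega)\leq f^{1/75}$, by \eqref{eq:f}.

Put $g_t=Q/q_t=\gcd(at+b,Q)$. For each $g\mid Q$, the $t$ with $g\mid g_t$ lie in a single class modulo $g$. If $g_t>f^2$, then $g_t$ has a divisor $g'p>f^2$ with $g'\leq f^2$ and $p$ prime. These $t$ thus have proportion $O(\tau\omega f^{-2})$.

For the remaining $t$ there are at most $\tau$ values of $g_t$. Suppose that a value $g$ is taken $z\geq2$ times, and put $q=Q/g$. The two extreme values of $t$ differ by at least $g(z-1)$, and by at most $2B$. It follows that
\[
Q\leq\frac{2BR}{z-1},\qquad\left|\beta-\frac aQ\right|\leq\frac{2R}{qB^jg(z-1)}.
\]
Thus $h_{j+1}(\beta)\leq2BR/(z-1)$, that is, $z\leq1+2BR/h_{j+1}(\beta)$. The lemma follows, since $B\geq f^2$.
\end{proof}

\subsection*{A fixed frequency}

\begin{lemma}\label{lem:frequency}
Let $1\leq J<d$ and put $W=\binom{d-J}{m-1}$. Let $\mathcal{Z}$ be a tuple of $l\geq0$ integer vectors of maximum norm at most $Z$, where $Z\geq1$, and suppose that $2^W\geq f(3WZ^m)^l$. Let $\bm\theta\in\R^{N_m}$, and let $\alpha\in\R$ satisfy $h_m(\alpha)\geq f^m$. Then the proportion of $\x\in I^d$ with
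\begin{equation}\label{eq:resonance}
\dist\left(\alpha\nu_m(\x)+\bm\theta,\ \Z^{N_m}+E_m(\mathcal{Z})\right)\leq\tfrac1{10}
\end{equation}
is at most $2^df^{-49J/50}$.
\end{lemma}

\begin{proof}
Put $K=f^{49/50}$, and suppose that the set $\mathcal{X}_d$ of solutions has density greater than $2^dK^{-J}$.

\emph{Step 1: a regular tree.} We use a standard pruning argument. Suppose that $\mathcal{X}_i\subset I^i$ has been defined. Call a prefix of length $i-1$ \emph{heavy} if it has at least $|I|/K$ extensions in $\mathcal{X}_i$, and \emph{light} if it has fewer, but at least one. One of the two classes accounts for at least half of $\mathcal{X}_i$. Let $\mathcal{X}_{i-1}$ be that class, and call the index $i$ heavy or light accordingly. In passing from $\mathcal{X}_i$ to $\mathcal{X}_{i-1}$, the density is multiplied by at least $1/2$ if $i$ is heavy, and by at least $K/2$ if $i$ is light. Since $\mathcal{X}_0$ has density $1$, fewer than $J$ indices are light.

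Let $\x\in\mathcal{X}_d$ be random, with each $x_i$ chosen uniformly among the extensions in $\mathcal{X}_i$ of the previous coordinates. Let $i_0$ be the largest heavy index, and choose $d-J$ other heavy indices. Let $\mathcal{M}$ be the set of the $W$ squarefree monomials of degree $m-1$ in the corresponding variables.

\emph{Step 2: a random form.} Choose $G'$ uniformly among the forms supported on $\mathcal{M}$ with coefficients in $\{0,1\}$. Choose $G''$ uniformly among such forms which agree with $G'$ on $\mathcal{Z}$. Put $G=G'-G''$; this is chosen independently of $\x$. Then $G$ has coefficients in $\{0,\pm1\}$ and vanishes on $\mathcal{Z}$. The probability that $G=0$ is $2^{-W}$ times the number of possible value vectors on $\mathcal{Z}$, so it is at most $1/f$.

For $\bm\xi\in\R^{\mathcal{M}}$, Jensen's inequality gives
\[
\phi(\bm\xi):=\E\,e^{2\pi iG\cdot\bm\xi}
=\E\left|\E\left(e^{2\pi iG'\cdot\bm\xi}\,\middle|\,G'|_{\mathcal{Z}}\right)\right|^2
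\geq\prod_{v\in\mathcal{M}}\cos^2(\pi\xi_v).
\]
The function $\phi$ is invariant under the group $\Gamma$ generated by $\Z^{\mathcal{M}}$ and the real multiples of the vectors $(v(\z))_v$, for $\z\in\mathcal{Z}$. Thus $\phi\geq0$ everywhere, and $\phi\geq1-\pi^2/25>1/2$ within distance $1/5$ of $\Gamma$.

Fix $x_1,\dots,x_{i_0-1}$. There are at least $2B/K$ possible values of $x_{i_0}$. Restrict \eqref{eq:resonance} to the monomials $X_{i_0}v$ with $v\in\mathcal{M}$, and subtract the relation for one of these values from the others. We find at least $2B/K$ integers $|t|\leq2B$ for which $(t\alpha v(\x))_v$ is within $1/5$ of $\Gamma$. The Fej\'er kernel satisfies
\[
\sum_{|t|\leq4B}\left(1-\frac{|t|}{4B}\right)e^{2\pi it\beta}\leq\frac{4B}{\max(1,B\langle\beta\rangle)}\leq\frac{4B}{h_1(\beta)}.
\]
Take $\beta=\alpha G(\x)$ and average, first over $G$ and then over $\x$. This gives
\begin{equation}\label{eq:lower}
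\E\,\frac f{h_1(\alpha G(\x))}\geq\frac f{8K}=\frac{f^{1/50}}8.
\end{equation}

\emph{Step 3: passing to the leading coefficient.} Fix $G\neq0$ and put $G_1=G$. For $j<m$, let $i_j$ be the largest index occurring in $G_j$, and write $G_j=X_{i_j}G_{j+1}+G_j'$. Both $G_{j+1}$ and $G_j'$ involve only variables of index less than $i_j$, and $G_m=\pm1$. Define
\[
Y_j=\min\left(f,\frac{f^j}{h_j(\alpha G_j(\x))}\right).
\]
By hypothesis $Y_m\leq1$. We claim that $\E Y_j\leq2+\E Y_{j+1}$.

Condition on the coordinates of index less than $i_j$. These determine $Y_{j+1}$, and we may assume that $Y_{j+1}<f$. As $i_j$ is heavy, $x_{i_j}$ is uniform on a subset of $I$ of density at least $1/K$. For $1\leq u\leq f$, apply Lemma~\ref{lem:progression} with $\beta=\alpha G_{j+1}(\x)$, $\gamma=\alpha G_j'(\x)$ and $R=f^j/u$. Since $B\geq f^4$, the conditional probability that $Y_j\geq u$ is
\[
\ll\frac K{fu^3}+Kf^{1/75}\left(\frac1{f^2}+\frac{Y_{j+1}}{fu}\right).
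\]
The integral of this over $1\leq u\leq f$ is $O(f^{-1/150}(1+Y_{j+1}\log f))$, which is at most $1+Y_{j+1}$. The claim follows.

Hence $\E Y_1\leq2m$ for each $G\neq0$. The left-hand side of \eqref{eq:lower} is therefore at most $2m+1$, contradicting \eqref{eq:f}.
\end{proof}

\subsection*{Completion of the proof}

We now prove Proposition~\ref{prop:free}. If $\Xi$ is not free, there are $\y\in\Z^{N_n}\setminus E_n(\Xi)$ and $\alpha_1,\dots,\alpha_k\in\R$ with
\[
\Bigl\|\y-\sum_j\alpha_j\nu_n(\x_j)\Bigr\|<\frac1d.
\]
For a frequency attached to $\x_j$, the functions $h_m$ are always taken with $B=B_j$. Put $R_1=\exp(d^{202})$.

\emph{Large frequencies.} Suppose that $R\leq h_n(\alpha_j)<2R$ for some $j$ and some $R=2^iR_1$ with $i\geq0$. Fix the other $k-1$ vectors and call their tuple $\mathcal{Z}$. We have $\|\nu_n(\x_j)\|\leq2^dB_j^n$. So every $\alpha$ within $2^{-d}B_j^{-n}/20$ of $\alpha_j$ satisfies \eqref{eq:resonance} with $\x=\x_j$ and $\bm\theta=\bm0$, and has $R/2\leq h_n(\alpha)\leq4R$.

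We apply Lemma~\ref{lem:frequency} with
\[
m=n,\qquad J=\lceil4.2n\rceil,\qquad f=(R/2)^{1/2n},\qquad Z=2e^L.
\]
Condition \eqref{eq:f} holds because $R_1\leq R\leq B_j^{n/2}$. By Stirling's formula,
\[
W\geq\binom{\lfloor3.7n\rfloor}{n-1}\geq8.5^n\geq1.3^d.
\]
This is much larger than $dL$, so the condition on $W$ also holds. Integrate the conclusion of the lemma over the $\alpha\in\R/\Z$ with $R/2\leq h_n(\alpha)\leq4R$. The proportion of $\x_j$ in question is then
\[
\ll2^dR^2\cdot2^df^{-49J/50}\ll4^dR^{2-2.05}.
\]
The sum over $j$ and $R$ is $O(\exp(-d^{201}))$.

\emph{Small frequencies.} Suppose now that $h_n(\alpha_j)<R_1$ for all $j$. Put $m=\max(k,205)$ and $P=d^{1/(k+2)}$. We claim that there are $\beta_1,\dots,\beta_k\in\R$ with
\begin{equation}\label{eq:small}
\dist\Bigl(\sum_j\beta_j\nu_m(\x_j),\Z^{N_m}\Bigr)\leq\frac1{20},
\qquad
P\leq\max_jh_m(\beta_j)\leq R_1.
\end{equation}
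Choose a monomial $v$ of degree $n-m$ with $\y'=v\circ\y\notin E_m(\Xi)$, and put $\alpha_j'=v(\x_j)\alpha_j$. Then $\y'$ is within $1/d$ of $\sum\alpha_j'\nu_m(\x_j)$, and $h_m(\alpha_j')\leq h_n(\alpha_j)$. If some $h_m(\alpha_j')\geq P$, we take $\beta_j=\alpha_j'$ for all $j$.

Otherwise there is a positive integer $Q\leq P^k$ with $Q\alpha_j'=a_j+\theta_j$, where $a_j\in\Z$ and $|\theta_j|B_j^m\leq P^k$. The integer vector $Q\y'-\sum a_j\nu_m(\x_j)$ is non-zero, and it lies within $P^k/d$ of $\sum\theta_j\nu_m(\x_j)$. Hence $|\theta_j|B_j^m\geq1/2k$ for some $j$. Take $\beta_j=\lceil2kP\rceil\theta_j$. The distance in \eqref{eq:small} is then $O(1/P)$. Also $|\beta_j|B_j^m\leq d$, so that $h_m(\beta_j)=\max(1,|\beta_j|B_j^m)$. This proves the claim.

Suppose that the maximum in \eqref{eq:small} is attained at $j$ and lies in $[R,2R)$, where $R=2^iP$. We may move each $\beta_{j'}$ by $2^{-d}B_{j'}^{-m}/20k$ while keeping the distance at most $1/10$. For fixed frequencies and fixed $\x_{j'}$ with $j'\neq j$, apply Lemma~\ref{lem:frequency} with
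\[
l=0,\qquad\bm\theta=\sum_{j'\neq j}\beta_{j'}\nu_m(\x_{j'}),\qquad J=\lfloor d/2\rfloor,\qquad f=(R/2)^{1/2m}.
\]
The hypotheses hold because $m$ is fixed, $P/2\leq R/2\leq\min(R_1,B_j^{m/2})$ and $W\geq d^{203}$. Integrating over all $k$ frequencies, we obtain a proportion
\[
\ll(2^dR^2)^k\cdot2^d(R/2)^{-d/5m}.
\]
The sum over $j$ and $R\geq P$ is at most $d^{-cd}$ for some $c=c(k)>0$. This proves Proposition~\ref{prop:free}.

\section{The moments}\label{sec:moments}

Put $w(\x)=1/\|\nu(\x)\|$. For a primitive vector this is $1/\det\Lambda_{\x}$. By homogeneity, the integral of $w$ over $B<|\x|\leq B'$ is $\kappa_d\log(B'/B)$.

\subsection*{The weight}

\begin{lemma}\label{lem:scaling}
Every non-zero $\x\in\R^d$ has a positive multiple $\ba$ with
\[
\tfrac12\leq|\ba|<1,\qquad\|\nu(\ba)\|^2\geq\frac1{4d}\prod_i(1-a_i^2)^{-1}.
\]
\end{lemma}

\begin{proof}
The numbers $b_j=\|\nu_j(\x)\|^2$ have generating function $\prod_i(1-x_i^2z)^{-1}$. They form a log-concave sequence, being a convolution of geometric sequences. We have $b_{d+1}\geq|\x|^2b_d$ and
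\[
(d+1)b_{d+1}=\sum_{e_1+\dots+e_d=d}x_1^{2e_1}\cdots x_d^{2e_d}\sum_i(e_i+1)x_i^2\leq2d|\x|^2b_d.
\]
Take $\ba=u\x$ with $u^2=(1-1/d)b_d/b_{d+1}$. Then $1/2\leq|\ba|<1$. Log-concavity gives $b_ju^{2j}\leq(1-1/d)^{j-d}b_du^{2d}$ for all $j\geq0$, and we sum over $j$.
\end{proof}

\begin{lemma}\label{lem:weight}
We have $d(\pi/2)^d\ll\kappa_d\ll d^{3/2}(\pi/2)^d$, and hence $\pi^d\ll c_d\ll d^{5/4}\pi^d$. Moreover, for $B\geq1$,
\[
\sum_{\x\in\Z^d,\ 0<|\x|\leq B}w(\x)\leq1.77^d\log(4B).
\]
\end{lemma}

\begin{proof}
For $\bm\xi\in(-1,1)^{d-1}$ we have $\|\nu(1,\bm\xi)\|^2\leq\prod(1-\xi_i^2)^{-1}$. Integrating over the faces of the cube gives $\kappa_d\geq2d(\pi/2)^{d-1}$.

Write $\chi(t)=\max(0,1-t^2)^{1/2}$. With $u$ as in the last proof, $w(\x)\leq2\sqrt d\prod_iu\chi(ux_i)$. Decreasing $u$ by a factor between $1-1/d$ and $1$ divides this product by at most $4$. Thus
\[
w(\x)\leq8d^{3/2}\int_{1/(4|\x|)}^{1/|\x|}\prod_{i=1}^du\chi(ux_i)\,\frac{du}u.
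\]
Since $\int\chi=\pi/2$, integration over $1<|\x|\leq2$ gives the upper bound for $\kappa_d$.

For the last assertion it suffices to show that $\Sigma(u)=\sum_{t\in\Z}u\chi(ut)$ is at most $1.765$ for $0<u\leq1$. If $u\geq1/2$, then $\Sigma(u)=u(1+2\sqrt{1-u^2})<1.761$. If $u<1/2$, put $\delta=1-u\lfloor1/u\rfloor$. The polygon with vertices $(\pm1,0)$ and $(ut,\chi(ut))$, for $|ut|\leq1$, is inscribed in the half-disc and has area $\Sigma(u)-(u-\delta)\chi(1-\delta)$. Therefore
\[
\Sigma(u)\leq\frac\pi2+(u-\delta)\sqrt{2\delta}\leq\frac\pi2+\left(\frac{2u}3\right)^{3/2}<1.764.\qedhere
\]
\end{proof}

We record a consequence. Suppose that $\log B\ll d^2$. By Lemmas~\ref{lem:probability} and~\ref{lem:weight}, the expected number of points $\x\in V(\Q)$ with $H(\x)\leq B$ and $\mu_d(\x)\geq1.5^{-d}$ is
\begin{equation}\label{eq:small-good}
\ll d^2\,1.77^d\varpi\ll d^2(3.54/3.6)^d=o(1).
\end{equation}
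In particular, almost no $V$ has a point of height at most $d^5$.

\subsection*{Sums of inverse determinants}

Let $\mathcal{I}$ be a disjoint union of boundedly many intervals $(B,B']$ with integer endpoints, where $B\geq d^5$ and $2B\leq B'\leq e^L$. Let $\ell$ be the sum of the numbers $\log(B'/B)$, and let $\mathcal{W}$ be the set of points with height in $\mathcal{I}$. We call a tuple \emph{totally free} if all its non-empty subtuples are free.

\begin{lemma}\label{lem:determinants}
Summing over ordered $k$-tuples of distinct points of $\mathcal{W}$, we have
\[
\sum_\Xi\frac1{\det\Lambda_\Xi}\sim\left(\frac{\kappa_d\ell}2\right)^k.
\]
The tuples which are not totally free contribute $o((\kappa_d\ell)^k)$.
\end{lemma}

\begin{proof}
We sample $k$ integer vectors with $|\x|\in\mathcal{I}$ independently, with probabilities proportional to $w(\x)$. Two observations control this measure.

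(a) We have $|\partial_i\log w(\x)|\leq d\|\nu_{d-1}(\x)\|/\|\nu(\x)\|\leq d/|\x|$. So $w$ changes by a factor $1+o(1)$ when each coordinate moves by at most $d$. Comparison with the integral shows that, for $q\leq d$, each class modulo $q$ has total weight $(1+o(1))q^{-d}\kappa_d\ell$.

(b) Our vectors lie in $O(\ell)$ dyadic shells $B/2<|\x|\leq B$, on which $w\leq(2/B)^d$. Also $\kappa_d\geq1$. So if an event occupies a proportion at most $\delta$ of each product of such shells, it has probability at most $O(1)^d\delta$.

In particular, the sample consists of primitive vectors defining distinct points, except with probability $O(2^{-d})$. For such a sample put
\[
\Pi=\frac{\prod_j\|\nu(\x_j)\|}{\det\Lambda_\Xi},
\]
and put $\Pi=0$ otherwise. The sum in the lemma is $(1+o(1))(\kappa_d\ell/2)^k\,\E\Pi$.

For distinct points $\x,\x'$, labelled so that $|\x|\leq|\x'|$, let $g$ be the greatest common divisor of the $2\times2$ minors of $(\x,\x')$. Put
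\[
\sigma=\frac{\dist(\x',\R\x)}{\sqrt d\,|\x'|}.
\]
This is at most the sine of the angle between the two vectors.

Fix $\x$, and let $\x'$ lie in the shell of size $B$. Then $g\leq2B^2$ and $\sigma\geq1/(dB^2)$. The condition $g=q$ confines $\x'$ to $q$ classes modulo $q$, and so to a proportion $O(1)^dq\min(q,B)^{-d}$. For $1\leq T\leq B$, the vectors with $\sigma\leq1/T$ are covered by $O(T)$ balls of radius $2\sqrt dB/T$, each containing $O(B/T)^d$ integer points. By (b), it follows that
\begin{equation}\label{eq:tail}
\Pr\bigl(\max(g,1/\sigma)\geq T\bigr)\leq O(1)^dT^{-d/4}\qquad(T\geq2).
\end{equation}
Hence every fixed moment of $g/\sigma$ is bounded. Call the pair \emph{regular} if $g=1$ and $\sigma\geq d^{-1/4}$. Using (a) for $2\leq g\leq d$, and \eqref{eq:tail} otherwise, we see that a pair is irregular with probability $O(2^{-d})$.

We next estimate $\Pi$. Evaluation at $\x_j$ maps $\Lambda_{\x_1,\dots,\x_{j-1}}$ onto an ideal $\gamma_j\Z$. Let $\delta_j$ be the distance from $\nu(\x_j)$ to the span of the previous $\nu(\x_i)$. Then $\det\Lambda_\Xi=\prod_j\delta_j/\gamma_j$. Consider the forms $\ell_1\cdots\ell_{j-1}G$, where $\ell_i$ is linear and vanishes at $\x_i$.

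Taking integral $\ell_i$ and monomials $G$ shows that $\gamma_j$ divides $\prod_{i<j}g_{ij}$. Alternatively, take $\ell_i$ of norm $1$ with $|\ell_i(\x_j)|\geq\sigma_{ij}\|\x_j\|$, and let $G$ have coefficient vector $\nu_{d-j+1}(\x_j)$. Multiplication by $\ell_i$ increases norms by a factor of at most $\sqrt d$, and $\|\nu_{m+1}(\x)\|\leq\|\x\|\|\nu_m(\x)\|$. Thus $\delta_j\geq\|\nu(\x_j)\|\prod_{i<j}\sigma_{ij}/\sqrt d$. Altogether
\[
\Pi\leq\prod_{i<j}\frac{\sqrt d\,g_{ij}}{\sigma_{ij}},
\]
and H\"older's inequality gives $\E\Pi^2\leq d^{O(1)}$. So any event of probability $O(2^{-d})$ contributes $o(1)$ to $\E\Pi$. This applies to tuples containing an irregular pair. By (b) and Proposition~\ref{prop:free}, it also applies to tuples which are not totally free.

It remains to show that $\Pi=1+o(1)$ when all pairs are regular. In this case every $\gamma_j$ equals $1$, so it is enough to show that the vectors $\nu(\x_j)$ are nearly orthogonal. Rescale a regular pair to $\ba,\ba'$ as in Lemma~\ref{lem:scaling}. The inner product $\nu(\ba)\cdot\nu(\ba')$ is the coefficient of $z^d$ in $\prod(1-za_ia_i')^{-1}$. For $|z|=1$ we have
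\[
|1-za_ia_i'|^2=(1-a_i^2)(1-a_i'^2)+|za_i-a_i'|^2,
\]
and $\sum|za_i-a_i'|^2\geq\dist(\ba',\R\ba)^2\geq\sqrt d/4$. Cauchy's inequality now gives
\[
\frac{|\nu(\ba)\cdot\nu(\ba')|}{\|\nu(\ba)\|\|\nu(\ba')\|}
\leq4d\max_{|z|=1}\prod_i\left(1+|za_i-a_i'|^2\right)^{-1/2}
\leq4d\,e^{-\sqrt d/32}=o(1).\qedhere
\]
\end{proof}

\subsection*{Completion of the proofs}

Put $\lambda=\varpi\kappa_d\ell/2=c_d\ell/A$. Let $Z_k$ be the number of totally free ordered $k$-tuples of distinct points of $\mathcal{W}$ lying on $V$, and write $Z=Z_1$. By \eqref{eq:monotone}, Lemma~\ref{lem:probability} applies to every tuple counted by $Z_k$. By Lemma~\ref{lem:extension}, it also applies to such a tuple followed by \emph{any} further free point. Lemma~\ref{lem:determinants} therefore gives
\begin{equation}\label{eq:moments}
\E_AZ_k\sim\lambda^k,\qquad\E_A\bigl(Z_k(Z-k)\bigr)\sim\lambda^{k+1}.
\end{equation}
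All free points are good. The same two lemmas show that the expected number of good points of $\mathcal{W}$ on $V$ which are not free is $o(\lambda)$. By \eqref{eq:small-good}, points of height at most $d^5$ may be ignored. It is therefore enough to study $Z$.

\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
Take $\mathcal{I}=(d^5,\lfloor B\rfloor]$. Since $A/c_d\geq1.14^d$, we have $\ell\sim\log B$. The case $k=1$ of \eqref{eq:moments} gives $\E_AZ\sim\lambda$ and $\E_AZ(Z-1)\sim\lambda^2$. As $\lambda\to\infty$, the variance of $Z$ is $o(\lambda^2)$, and we apply Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
Let $\mathcal{I}$ describe the integer heights $H>d^5$ with $c_dA^{-1}\log H\in U$. This is admissible because $1.14^d\leq A/c_d\ll(4/\pi)^d=o(L)$. The number $\lambda$ tends to the length $|U|$ of $U$.

The random variable $Z_k(Z-k)-Z_{k+1}$ is a non-negative integer, and its expectation is $o(1)$ by \eqref{eq:moments}. By induction on $k$, almost every $V$ satisfies
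\[
Z_k=Z(Z-1)\cdots(Z-k+1).
\]
Furthermore $Z_k\leq Z^k$, so $\E_AZ_k^{1+1/k}\leq\E_A(Z_kZ)=O(1)$. Thus $Z_k$ is uniformly integrable. The laws of $Z$ are tight, and it follows that every limit law has $k$th factorial moment $|U|^k$ for all $k$. This characterises the Poisson distribution. The statement about $M^{\mathrm g}(V)$ is the case $U=(0,u]$.
\end{proof}

\section{Minimal height of a rational point}\label{sec:minimal}

We have $c_dL/A\gg(1.29\pi/4)^d\to\infty$. Taking $B=e^L$ in Theorem~\ref{thm:asymptotic} shows that almost every $V$ has a rational point of height at most $\exp(1.29^d)$. To prove Theorem~\ref{thm:main}, it remains to establish the lower bound and smoothness.

\begin{remark}
The existence of a point uses only the case $k=1$ of \eqref{eq:moments}, for which $A\geq3^d$ suffices. The stronger assumption $A\geq3.6^d$ serves to handle all good points and to exclude small ones.
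\end{remark}

\subsection*{The lower bound}

Put $B=A^{d/8}\leq2^{d^2/4}$ and $\varepsilon=1.5^{-d}$. The points with $H(\x)\leq B$ and $\mu_1(\x)\geq\varepsilon$ are dealt with by \eqref{eq:monotone} and \eqref{eq:small-good}.

For any other point $\x$ of height at most $B$, let $\mathcal{Y}$ be the set of vectors of norm at most $\varepsilon$ in the projection of $\Z^d$ to $\x^\perp$. Let $\mathcal{L}$ be the lattice of integer vectors in the span of $\x$ and $\mathcal{Y}$, with rank $r\geq2$ and determinant $D$. The projection of $\mathcal{L}$ has determinant $D/\|\x\|\leq\varepsilon^{r-1}$. Blichfeldt's inequality gives
\begin{equation}\label{eq:Y}
\#\mathcal{Y}\leq d^{O(r)}\varepsilon^{r-1}\frac{\|\x\|}D.
\end{equation}

Put $s=A\sqrt{2\pi/N}\geq1.8^d$. By Lemma~\ref{lem:count} and \eqref{eq:volume}, the uniform distribution on primitive coefficient vectors of norm at most $A$ is at most $O(2^d)$ times the Gaussian distribution on $\Z^N$ with parameter $s$. We may therefore work with a form $F$ whose coefficients are independent Gaussian integers in $\Z$. The characteristic function of a coefficient at $\theta\in\R/\Z$ lies between $0$ and $\min(1,3e^{-\pi s^2\langle\theta\rangle^2})$, by Poisson summation.

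Suppose that $|x_1|=|\x|=q$, as we may, and write $F=\sum_jX_1^{d-j}F_j(X_2,\dots,X_d)$. For each $j\geq1$, the equation $F(\x)=0$ determines $F_j(\x)$ modulo $q$ in terms of $F_{j+1},\dots,F_d$. Fourier inversion bounds the probability of any one residue class by
\begin{equation}\label{eq:digit}
\frac1q\left(1+\#\left\{b\bmod q:\left\langle\frac{bv(\x)}q\right\rangle\leq\frac ds\text{ for all }v\right\}\right),
\end{equation}
where $v$ runs over the monomials of degree $j$ in $X_2,\dots,X_d$. Here we used $3e^{-\pi d^2}\leq1/q$.

Consider $u=\sum_{i\geq2}t_ix_i^{j-1}$, with integers $t_i$ chosen uniformly in $[1,d^2]$. Since $\x$ is primitive, a prime power $p^a$ dividing $q$ divides $u$ with probability at most $p^{-a}+d^{-2}$. The mean of $\log\gcd(u,q)$ is thus at most
\[
\sum_{p\mid q}\frac{\log p}{p-1}+\frac{\log q}{d^2}\ll\log d.
\]
Fix $u$ with $\gcd(u,q)\leq d^{O(1)}$. If $b$ is counted in \eqref{eq:digit}, then $\langle bux_i/q\rangle\leq d^4/s$ for all $i$. So the integer vector nearest to $bu\x/q$ projects to an element of $\mathcal{Y}$. Its first coordinate is $\pm bu$, so this element determines $bu$ modulo $q$. Hence \eqref{eq:digit} is at most $d^{O(1)}\#\mathcal{Y}/q$. Multiplying over $1\leq j\leq d$ and using \eqref{eq:Y}, we obtain
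\[
\Pr(F(\x)=0)\leq d^{O(rd)}\varepsilon^{(r-1)d}D^{-d}.
\]

A given $\mathcal{L}$ contains at most $(3B)^r$ vectors with $|\x|\leq B$. It is determined by $r$ vectors realising its successive minima, and by Minkowski's second theorem the product of their norms is at most $r^{r/2}D\leq d^dB$. Consequently
\[
\sum_{\mathcal{L}}D^{-d}\leq r^{rd/2}\Biggl(\sum_{0<|\y|\leq d^dB}|\y|^{-d}\Biggr)^r\leq d^{O(rd)}.
\]
The probability that $V$ contains one of the remaining points is therefore
\[
\ll2^d\sum_{r\geq2}\left(d^{O(d)}B\varepsilon^{d/2}\right)^r=o(1),
\]
since $B\varepsilon^{d/2}\leq(8/9)^{d^2/4}$. Thus $M(V)>A^{d/8}$ for almost every $V$.

\subsection*{Smoothness}

We adapt Poonen's sieve \cite{Poo} to growing dimension. For coefficients $\pm1$, smoothness was conjectured in \cite{BS} and proved by Ono and Swaminathan \cite{OS}, also by reduction to a finite field.

Fix a prime $p$. By Lemma~\ref{lem:count}, applied to the cosets of $p\Z^N$, the reduction of a random coefficient vector is uniform up to an error $o(1)$ in total variation. It suffices to show that a uniformly random form over $\F_p$ is singular with probability at most $2/(p-1)+o(1)$, since $p$ can then be taken arbitrarily large.

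Put $r=\lfloor(d-1)/p\rfloor$. For a closed point $P$, in an affine chart containing it, let $U_j$ be the image in the residue field of the polynomials of degree at most $j$. Its dimension does not depend on the chart. We distinguish three types of point.

\emph{First type: $\dim U_r=\deg P$.} The ideal of $P$ is then generated in degree at most $r+1$. So polynomials of degree at most $2r+1\leq d$ surject onto the first-order neighbourhood of $P$, and the form is singular at $P$ with probability $p^{-d\deg P}$. There are at most $2p^{(d-1)j}$ closed points of degree $j$. The total contribution is at most $2/(p-1)$.

\emph{Second type: $\dim U_r\geq d^{3/2}$.} In each of the $d$ standard charts, write the random polynomial as $f=f_0+g_0^p+\sum_{i=1}^{d-1}X_ig_i^p$. Here $f_0$ and the $g_i$ are independent and uniform, of degrees at most $d$ and $r$ respectively. Reveal $f_0$, and then impose the equations $\partial_1f=0,\dots,\partial_{d-1}f=0$, $f=0$ in turn, revealing $g_1,\dots,g_{d-1},g_0$.

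By B\'ezout's inequality there are at most $d^d$ irreducible components at each stage. The next equation vanishes on a given component containing a point $P$ of this type with probability at most $p^{-d^{3/2}}$, because this prescribes the value of the new $g_i$ at $P$. If this never happens, the dimension of such components drops at each of the $d$ stages, and none survives. The contribution is at most $d^{d+2}p^{-d^{3/2}}=o(1)$.

\emph{Third type: $\dim U_r<\min(\deg P,d^{3/2})$.} We use the linear Kneser theorem \cite{HLX}. It states that non-zero subspaces $U,U'$ of a finite field satisfy $\dim UU'\geq\dim U+\dim U'-\dim\mathbb{K}$, where $\mathbb{K}$ is the subfield stabilising $UU'$. For $j<r$, let $\mathbb{K}$ be the stabiliser of $U_{j+1}$. It is a proper subfield, and $U_1\ni1$ generates the whole field, so $\dim\mathbb{K}U_1\geq2\dim\mathbb{K}$. Taking $U=U_j$ and $U'=\mathbb{K}U_1$ gives
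\[
\dim U_{j+1}\geq\dim U_j+\tfrac12\dim U_1.
\]
Hence $\dim U_r\geq r$ and $\dim U_1\leq m:=\lfloor3p\sqrt d\rfloor$. So $P$ lies in one of at most $p^{dm}$ linear subspaces of dimension $m-1$ defined over $\F_p$.

On a fixed such subspace, the $d-m$ normal derivatives are independent uniform forms of degree $d-1$. Impose their vanishing in turn. Except with conditional probability at most $d^mp^{-r}\leq p^{-r/2}$, each step lowers the dimension of every component containing a point of the third type. After $m$ successful steps no such component is left. The contribution is therefore at most
\[
p^{dm}\,2^d\,p^{-r(d-2m)/2}=o(1).
\]
This completes the proof of Theorem~\ref{thm:main}.

\begin{thebibliography}{HLX02}

\bibitem[Ban93]{Ban} W. Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. \textbf{296} (1993), 625--635.

\bibitem[Bli21]{Bli} H. F. Blichfeldt, \emph{Notes on geometry of numbers}, Bull. Amer. Math. Soc. \textbf{27} (1921), 150--153.

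\bibitem[BLS23]{BLS} T. Browning, P. Le Boudec and W. Sawin, \emph{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. \textbf{197} (2023), 1115--1203.

\bibitem[BS25]{BS} T. Browning and W. Sawin, \emph{Random Diophantine equations of large degree}, arXiv:2510.26191.

\bibitem[BZ26]{BZ} T. Browning and A. Zanoli, \emph{$99.99\%$ of cubic surfaces have a rational point}, arXiv:2611.33932.

\bibitem[CH03]{CH} A. Conca and J. Herzog, \emph{Castelnuovo--Mumford regularity of products of ideals}, Collect. Math. \textbf{54} (2003), 137--152.

\bibitem[CTS26]{CTS} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{Hasse principles from BSD for small Selmer corank}, arXiv:2612.02859.

\bibitem[HLX02]{HLX} X.-D. Hou, K. H. Leung and Q. Xiang, \emph{A generalization of an addition theorem of Kneser}, J. Number Theory \textbf{97} (2002), 1--9.

\bibitem[LB21]{LB} P. Le Boudec, \emph{Height of rational points on random Fano hypersurfaces}, Algebra Number Theory \textbf{15} (2021).

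\bibitem[MO90]{MO} J. E. Mazo and A. M. Odlyzko, \emph{Lattice points in high-dimensional spheres}, Monatsh. Math. \textbf{110} (1990), 47--61.

\bibitem[MR07]{MR} D. Micciancio and O. Regev, \emph{Worst-case to average-case reductions based on Gaussian measures}, SIAM J. Comput. \textbf{37} (2007), 267--302.

\bibitem[OS26]{OS} K. Ono and A. Swaminathan, \emph{On a conjecture of Browning and Sawin on random hypersurfaces with sign coefficients}, arXiv:2609.18879.

\bibitem[Poo04]{Poo} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. \textbf{160} (2004), 1099--1127.

\bibitem[PV04]{PV} B. Poonen and J. F. Voloch, \emph{Random Diophantine equations}, in Arithmetic of higher-dimensional algebraic varieties, Progr. Math. \textbf{226}, Birkh\"auser, 2004, 175--184.

\bibitem[Vaa85]{Vaa} J. D. Vaaler, \emph{Some extremal functions in Fourier analysis}, Bull. Amer. Math. Soc. \textbf{12} (1985), 183--216.

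\bibitem[Zan26]{Zan} A. Zanoli, \emph{Average density of rational points on quartic surfaces}, arXiv:2611.32640.

\end{thebibliography}

\end{document}
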